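\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Aaff}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sfa}{\mathsf{a}}
\DeclareMathOperator{\Imm}{Imm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{The growth rate of tangent curves to a smooth cubic}
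\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the growth rate of the number of rational plane curves maximally tangent to a smooth cubic. For every smooth cubic, the number of such curves of degree at most $d$, each counted once, is $e^{\kappa d+o(d)}$ with $\kappa=\frac{27\sqrt3}{4\pi}L(2,\chi_{-3})$. The same holds for the number of immersed ones. This is also the growth rate of the logarithmic Gromov--Witten invariants, which are therefore enumerative to leading exponential order. The curves are produced by a $p$-adic gluing construction governed by polynomials with prescribed critical values. Gluing removes the cusps of the curves being glued, and so converts their multiplicities into numbers of distinct curves.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $E\subseteq\PP^2$ be a smooth complex cubic. A \emph{tangent curve} of degree $d$ at $P\in E$ is an integral rational plane curve whose normalisation $f\colon\PP^1\to\PP^2$ satisfies
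\[ f^\star E=3d\cdot\infty,\qquad f(\infty)=P.\]
It is \emph{immersed} if $f$ is everywhere unramified. There are finitely many tangent curves of each degree. The logarithmic Gromov--Witten invariants of $(\PP^2,E)$ count them virtually, and these invariants are completely known \cite{Gat,GGR,Gra,Bou}.

The number of actual curves is much less well understood. It has been computed only in low degrees \cite{Tak1,Ran}. Barrott and Nabijou \cite{BN}, who use the invariants to follow embedded tangent curves through a degeneration of $E$, likewise rely on a low-degree classification. There are two obstacles. The invariants include contributions from multiple covers and reducible curves. They also count integral curves with multiplicities \cite{CGKT2}: each ordinary cusp, for example, contributes a factor of $2$. The first obstacle disappears at suitable contact points, but the second does not. A priori, an exponentially large invariant could be carried by a few very singular curves.

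In this paper we show that the actual number of curves has the same exponential growth as the invariants. No genericity assumption on $E$ is needed.

\subsection{The growth rate (\S\ref{sec: counting})} Let $\chi=\chi_{-3}$ be the non-trivial character modulo $3$, and put
\[ \kappa=9L'(-1,\chi)=\frac{27\sqrt3}{4\pi}L(2,\chi)=2.9075\ldots\]

\begin{introthm}\label{thm: A} Let $E$ be any smooth plane cubic. Let $A(d)$ be the number of tangent curves of degree at most $d$, counted without multiplicity, and let $A^{\mathrm{imm}}(d)$ be the number of these which are immersed. Then
\[ \lim_{d\to\infty}\frac{\log A(d)}{d}=\lim_{d\to\infty}\frac{\log A^{\mathrm{imm}}(d)}{d}=\kappa.\]
\end{introthm}

The lower bound is attained at individual contact points. Take a flex as the origin of $E$. We say that $P$ has \emph{level} $d$ if $d$ is the least positive integer with $3dP=0$. Such a point contributes a positive integer $m_d$ to the degree $d$ invariant. This is the number of tangent curves of degree $d$ at $P$ counted with multiplicity, and an immersed curve has multiplicity one.

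\begin{introthm}\label{thm: B} For every $E$ and every $\eta>0$ there is an integer $d$ with the following property. For every sufficiently large prime $p$, some point of level $pd$ supports at least $m_{pd}^{1-\eta}$ distinct immersed tangent curves of degree $pd$.
\end{introthm}

\subsection{Gluing at nearby torsion points (\S\S\ref{sec: perturb}--\ref{sec: gluing})} A union of tangent curves at $P$ cannot be smoothed to a tangent curve by varying $E$. However, if $p$ divides the total degree, there is a second admissible contact point $P'$ which is $p$-adically close to $P$. We show that moving the contact point to $P'$ smooths the union.

Suppose that $P$ has level $d$. Each tangent curve of degree $d$ at $P$ has $3d$ normalised parametrisations $\zeta$, and each of these has a leading coefficient $T(\zeta)$ at the contact point (\S\ref{sec: normal forms}).

\begin{introthm}[Theorem~\ref{thm: gluing}]\label{thm: C} Suppose that $P$ supports an immersed tangent curve of degree $cd$ with $c\geq2$. Let $p$ be a large prime, and let $n>c$ satisfy $p\mid n+c$. Consider a polynomial of degree $n+1$ in characteristic $p$ with $n$ distinct critical points, whose critical values are the reductions of $T(\zeta_1),\ldots,T(\zeta_n)$. If $\zeta_j$ has multiplicity $\mu_j$, then these data give rise to $\mu_1\cdots\mu_n$ distinct immersed tangent curves of degree $(n+c)d$ at $P'$.
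\end{introthm}

The singularities of the $\zeta_j$ are arbitrary. This is what allows us to use the virtual count $m_d$ without knowing anything about the curves which contribute to it.

\subsection{Relation to earlier work} Chen \cite{Che} proved that rational curves in the primitive class of a general K3 surface are nodal. No such theorem is known for $(\PP^2,E)$. The existence of infinitely many $\Aaff^1$-curves on log K3 surfaces is studied in \cite{CZ}. We are not aware of an earlier lower bound of the correct exponential order for any cubic.

The idea of constructing rational curves by lifting reducible curves from characteristic $p$ comes from work on K3 surfaces \cite{BHT,LL}. There the extra freedom is a jump in the Picard rank, whereas here it is a collision of torsion points. The deformation theory of a union of two immersed tangent curves is analysed in \cite{Tak2,CGKT2}. Lemma~\ref{lem: cusp} is a quantitative version of the classical argument which excludes cusps by counting the zeros of a first-order deformation.

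The constant $\kappa$ is the conifold value of the K\"ahler parameter of local $\PP^2$. Its role in the growth of the virtual counts goes back to \cite{KZ}, and the modular formulae used to evaluate it are those of \cite{RV,Sti}.

\subsection{Future directions} We do not prove that all tangent curves to a general cubic are immersed, nor that the curves constructed here are nodal. Our sharp lower bound is obtained along a sequence of degrees, which is why Theorem~\ref{thm: A} counts curves of degree at most $d$. It would be interesting to obtain it in every large degree, and to refine it by the limiting multi-degrees of \cite{BN}.

\subsection{User's guide} In \S\ref{sec: virtual} we recall the virtual counts and prove the upper bound. In \S\ref{sec: perturb} we study perturbations of a single tangent curve. In \S\ref{sec: gluing} we prove the gluing theorem, and in \S\ref{sec: counting} we iterate it. Gromov--Witten theory enters only through the results quoted in \S\ref{sec: known}.

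\section{Virtual counts and the upper bound}\label{sec: virtual}

\noindent In this section we work over $\C$.

\subsection{Known formulae}\label{sec: known} Let $N_d$ be the genus zero, degree $d$, maximal contact invariant of $(\PP^2,E)$. Let $N_d'$ be the genus zero invariant with a contact of order $3d-1$ at a fixed point and one free transverse contact. Put
\[ Q=q\prod_{n\geq1}(1-q^n)^{9n\chi(n)},\qquad Y=\prod_{n\geq1}\frac{(1-q^{3n})^3}{(1-q^n)^9},\qquad \frac1z=27+\frac1q\prod_{n\geq1}\frac{(1-q^n)^{12}}{(1-q^{3n})^{12}}.\]
We use the following published results.
\begin{itemize}
\item[(V1)] If $P$ has level $d$, the degree $d$ maximal contact stable maps with contact point $P$ form a finite scheme, whose points are the normalisations of tangent curves. Its length $m_d$ depends only on $d$, and is the contribution of $P$ to $N_d$. See \cite{CGKT1} and \cite[\S1.2]{Bou}.
\item[(V2)] We have $(-1)^{d-1}N_d=\sum_{e\mid d}(e/d)^2(-1)^{e-1}9e^2m_e$. This is \cite[Theorem~1.1]{Bou}, summed over the contact points.
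\item[(V3)] We have $1+\sum_{d\geq1}d^2N_dQ^d=\mathrm{d}\log q/\mathrm{d}\log Q=Y$. This is the mirror formula \cite{CKYZ,Gat,GGR}, in the modular parametrisation of \cite[\S2, Example~3]{Sti}.
\item[(V4)] We have $1+\sum_{d\geq1}(3d-1)N_d'Q^d=(Q/z)^{1/3}$. This is \cite[Theorem~1.1]{GRZ}, with the interpretation of the coefficients given there, in the same parametrisation.
\end{itemize}
Our sign for $Q$ is chosen so that the series in (V3) and (V4) begin $1+9Q+135Q^2$ and $1+2Q+5Q^2$.

\subsection{Growth of the invariants}

\begin{proposition}\label{prop: virtual growth} We have $\frac1d\log m_d\to\kappa$ as $d\to\infty$.\end{proposition}

\begin{proof} Write $q=\sum a_dQ^d$, with $a_1=1$. The series $Y=1+9q+\cdots$ has non-negative coefficients in $q$, and (V3) says that $(d-1)a_d$ is the coefficient of $Q^d$ in $q(Y-1)$. It follows that $a_d>0$ and that
\[ (i+j)a_{i+j}\geq a_ia_j,\qquad 9a_d\leq d^2N_d\leq d\,a_{d+1}.\]
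By the first inequality and the de Bruijn--Erd\H{o}s form of Fekete's lemma \cite{dBE}, the sequence $a_d^{1/d}$ has a limit. By the second, so does $N_d^{1/d}$. This limit is the reciprocal of the radius of convergence of $Y$ as a series in $Q$.

The function $\sum_{n,m\geq1}\frac{n\chi(n)}{m}e^{-nmx}$ has Mellin transform $\Gamma(s)\zeta(s+1)L(s-1,\chi)$. Since $L(-1,\chi)=0$, the function tends to $L'(-1,\chi)$ as $x\to0^+$. Hence $Q\to e^{-\kappa}$ as $q\to1^-$. By (V3), the map $q\mapsto Q$ is a real analytic diffeomorphism $[0,1)\to[0,e^{-\kappa})$. Moreover $Y\to\infty$ as $q\to1^-$. By Pringsheim's theorem the radius of convergence is $e^{-\kappa}$, so $\frac1d\log N_d\to\kappa$.

Finally, M\"obius inversion in (V2) gives $9d^2m_d=N_d+O\big(\sum_{e\leq d/2}N_e\big)$.\end{proof}

\subsection{The upper bound} Degenerate stable maps might contribute negatively to $N_d$, so we compare with $N_d'$ instead. The enumerative meaning of such invariants is studied in \cite{CC}.

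\begin{proposition}\label{prop: upper} The number of tangent curves of degree $d$ is at most $9d^2N_d'\leq e^{\kappa d+o(d)}$.\end{proposition}

\begin{proof} Let $V$ be the moduli space of pointed maps $f\colon(\PP^1,\infty)\to\PP^2$ of degree $d$ which are birational onto their image and satisfy $f^\star E\geq(3d-1)\cdot\infty$. It is locally defined by $3d-1$ equations in a smooth variety of dimension $3d$, so it has no isolated points.

The evaluation map $V\to E$ has finite fibres. Otherwise there would be a smooth curve $B$ and a dominant map $\PP^1\times B\to\PP^2$, with the preimage of $E$ supported on one or two disjoint sections, each contracted to a point. Take a two-form on $\PP^2$ with a simple pole along $E$. Its pullback has logarithmic poles with zero residues. It is therefore regular, and hence zero, which contradicts dominance.

So $V$ is a curve and $V\to E$ is open in the analytic topology. No fibre then has more points than a general fibre.

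Let $P\in E$ be very general, so that $P$ and the residual point $-(3d-1)P$ are distinct and non-torsion. Consider a relative stable map counted by $N_d'$. Each connected piece lying in the expansion projects to a point of $E$ and carries a marking. Each non-constant component in $\PP^2$ meets $E$ at both points, since neither is torsion. As the genus is zero, there is exactly one such component, with one contact over each point. The stable maps are thus the points of the fibre of $V$ over $P$, and this fibre has at most $N_d'$ points.

There are $9d^2$ possible contact points, which gives the first bound. The series in (V4) has non-negative coefficients and is real analytic on $[0,e^{-\kappa})$. Pringsheim's theorem gives the second bound.\end{proof}

\section{Perturbing a single tangent curve}\label{sec: perturb}

\noindent Fix a point $P$ of level $d$. Choose coordinates with $P=[1,0,0]$, in which $E$ has equation
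\[ F=X_0^2X_2+(\text{terms of degree at least two in }X_1,X_2).\]
We write $x=(x_1,x_2)$ for the affine coordinates on $X_0\neq0$, and $y=F(1,x)$. Throughout, $e$ denotes a multiple of $d$.

\subsection{Normal forms}\label{sec: normal forms} We need Abel's theorem in families. Suppose that $f\colon\PP^1_A\to\PP^2_A$ has degree $e$ and that $f^\star E$ is a sum of sections $\sigma_i$. Then
\begin{equation}\label{eqn: Abel} \textstyle\sum_i f(\sigma_i)=0\quad\text{in }E(A).\end{equation}
Indeed, the sum defines a morphism from an open subset of an affine space of maps to $E$. Such a morphism is constant, and its value on a cover of a line is zero. This holds over any base ring over which $E$ is smooth.

\begin{definition} A \emph{normal form} of degree $e$ is a triple $\zeta=(\ell,w)=(\ell,w_1,w_2)$ of polynomials in $t$ such that
\[ \ell=t^e+O(t^{e-2}),\qquad w=(T,S)\,t^{e-1}+O(t^{e-2}),\qquad F(\ell,w)=1.\]
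We let $Z_e\subseteq\Aaff^{3e-1}$ be the scheme of normal forms.\end{definition}

The coefficient of $t^{3e-1}$ in $F(\ell,w)$ is $S$, so $S$ lies in the ideal of $Z_e$. The map defined by $\zeta$ is unramified at $\infty$ if and only if $T(\zeta)\neq0$.

By \eqref{eqn: Abel}, the contact point is constant in any family of maximally tangent maps. The coordinates $t$ which put such a family into normal form make up a torsor under the $3e$th roots of unity. These roots of unity act on $T$ by a faithful character. So by (V1), the scheme $Z_d$ is finite of length $3d\,m_d$. We write $\mu(\zeta)$ for its length at $\zeta$.

\begin{lemma}\label{lem: rigid} Let $f$ be the normalisation of an immersed tangent curve of degree $D$. Every first-order deformation of $f$ preserving $f^\star E=3D\cdot\infty$ and $f(\infty)$ comes from an affine substitution in $t$.\end{lemma}

\begin{proof} The normal bundle of $f$ has degree $3D-2$. The deformation gives a section which vanishes to order at least $3D-1$ at $\infty$, and is therefore zero. So the deformation is given by a vector field on $\PP^1$, which vanishes at $\infty$.\end{proof}

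\subsection{The perturbed equations} The scheme $Z_e$ is defined by $3e$ equations in $3e-1$ variables. We now show that one equation is redundant, and compute what it becomes after a perturbation.

Let $R$ be a complete discrete valuation ring with uniformiser $\pi$ and algebraically closed residue field $k$. Assume that $F$ is defined over $R$, that $E$ is smooth over $R$, and that $3e$ is a unit. Let $\OO$ be the completed local ring of $\Aaff^{3e-1}_R$ at a point of $Z_e(k)$, and let $\Ical\subseteq\OO$ be the ideal of $Z_e$.

Let $A$ be a complete Noetherian local $\OO$-algebra, and let $A\langle t\rangle$ be the ring of power series whose coefficients tend $\pi$-adically to zero. For $h\in A\langle t\rangle^2$ and $a\in A\langle t\rangle$, we let $\Ecal(h,a)\in A^{3e}$ be the vector of coefficients of the remainder of
\[ F(\ell,w+\ell h)-a\]
on division by $\ell^3$.

\begin{lemma}\label{lem: balancing} There is an invertible matrix over $\OO$ which transforms $\Ecal$ into $(\Ecal',\Ecal'')\in A^{3e-1}\times A$, with the following properties.
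\begin{enumerate}
\item The entries of $\Ecal'(0,1)$ generate $\Ical$.
\item Let $\eps\in\pi R$ and $s=\eps t$. Suppose that $h=\eps H(s)$ and $a=\sfa(s)$, where $H\in A[[s]]^2$, $H_2(0)\in\pi A$ and $\sfa\in1+sA[[s]]$. Then $\Ecal''(h,a)=\eps G$ with
\[ G\equiv 3eH_1(0)-T\sfa'(0)=-\Res_{s=0}\Big(\frac Ts+H_1\Big)\,\mathrm{d}\log\big(\sfa\, s^{-3e}\big)\mod(\pi,\Ical).\]
\end{enumerate}
\end{lemma}

\begin{proof} Let $h_\xi=(\xi,O(\xi^2))$ be the formal point of $E$ with $x_1=\xi$. Work over the quotient of $\OO[[\xi,\alpha]]$ by the entries of $\Ecal(h_\xi,1+\alpha t)$. The polynomial $F(\ell,w+\ell h_\xi)$ has degree less than $3e$, so over this quotient it equals $1+\alpha t$. The corresponding map meets $E$ with multiplicity $3e-1$ at $\infty$, where $x_1=\xi$. It meets $E$ once more at $1/t=-\alpha$, where $x_1=\xi-T\alpha+O(\alpha^2)$.

Apply \eqref{eqn: Abel} in the formal group centred at $P$, using $3eP=0$. We obtain a vector $\Lambda$ over $\OO[[\xi,\alpha]]$ with
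\[ \Lambda\cdot\Ecal(h_\xi,1+\alpha t)\equiv3e\,\xi-T\alpha\mod(\xi,\alpha)^2.\]
Let $\Lambda_0$ be its value at $\xi=\alpha=0$. Comparing constant and linear terms gives
\[ \Lambda_0\cdot\Ecal(0,1)=0,\qquad \Lambda_0\cdot\partial_\xi\Ecal\equiv3e,\qquad \Lambda_0\cdot\partial_\alpha\Ecal\equiv-T,\]
where the congruences are modulo $\Ical$. In particular some entry of $\Lambda_0$ is a unit. Define $\Ecal'$ by omitting the corresponding entry of $\Ecal$, and put $\Ecal''=\Lambda_0\cdot\Ecal$. The first identity gives (1). Expanding $\Ecal''(h,a)$ modulo $\eps^2$ gives (2).\end{proof}

\subsection{A perturbation which removes all cusps} Let $W$ be the affine variety of pairs $(g,t_\star)$, where $g=(g_0,g_1,g_2)$ is a triple of polynomials with
\[ \deg g_0\leq d,\qquad \deg g_1,\deg g_2\leq d+1,\qquad g'(t_\star)=0.\]
For $i=1,2$ let $\nu_i$ be the coefficient of $t^{d+1}$ in $g_i$. Let $J$ be the ideal generated by the coefficients of $F(g)-1$. The next lemma says that a cuspidal approximate solution of $F(g)=1$ cannot have $\nu_1$ larger than the error.

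\begin{lemma}\label{lem: cusp} Let $(\zeta,t_\star)\in W(\C)$ with $\zeta\in Z_d(\C)$. Then $\nu_1$ is integral over $J$ in the local ring of $W$ at this point.\end{lemma}

\begin{proof} By the valuative criterion for integral dependence, it is enough to show that $\ord\nu_1\geq\ord J$ along every $\C[[s]]$-point of $W$ centred at $(\zeta,t_\star)$. Suppose instead that $m=\ord\nu_1<\ord J$. The coefficient of $t^{3d+1}$ in $F(g)$ has the form $u_1\nu_1+u_2\nu_2$ with $u_2$ a unit. Hence $\ord\nu_2\geq m$.

We work modulo $s^{m+1}$, so that $F(g)=1$. Put $\dot g=s\,\partial_sg$ and $\nabla=(\nabla F)(g)$. Then $\nabla\cdot g=3$ and $\nabla\cdot g'=\nabla\cdot\dot g=0$. It follows that
\[ g'\times\dot g=\varphi\,\nabla,\qquad\text{where }\varphi=\tfrac13\det(g,g',\dot g).\]
The last component of this identity is
\[ g_0'\,\dot g_1-g_1'\,\dot g_0=\varphi\cdot\frac{\partial F}{\partial X_2}(g).\]
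The left-hand side has degree at most $2d$ in $t$, and its coefficient of $t^{2d}$ is $dm\nu_1\neq0$. Since $s$ divides $\varphi$, we have $\varphi\nu_1=\varphi\nu_2=0$. So on the right-hand side we may replace $\frac{\partial F}{\partial X_2}(g)$ by a polynomial of degree $2d$ whose leading coefficient is a unit. Therefore $\varphi$ is non-zero and independent of $t$. But $\varphi(t_\star)=0$, because $g'(t_\star)=0$. This is a contradiction.\end{proof}

\section{Gluing at nearby torsion points}\label{sec: gluing}

\noindent In this section $P$ has level $d$ and supports an immersed tangent curve of degree $cd$, where $c\geq2$. We fix a normal form $\zeta_0$ of this curve.

\subsection{Reduction modulo $p$} For every sufficiently large prime $p$, our data can be defined over a complete discrete valuation ring $R$ of characteristic zero, with algebraically closed residue field $k$ of characteristic $p$, such that the following hold. A bar denotes reduction.
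\begin{itemize}
\item[(R1)] The cubic $E$ is smooth over $R$, and $p\nmid6dc(c-1)$.
\item[(R2)] The points $\zeta$ of $Z_d$ are defined over $R$. They have distinct reductions, at which the special fibre of $Z_d$ has length $\mu(\zeta)$. Distinct values of $T$ have distinct reductions.
\item[(R3)] The map $\bar\zeta_0$ is unramified, and is a reduced isolated point of the special fibre of $Z_{cd}$.
\item[(R4)] Let $(g,t_\star)$ be a point of $W$ over a finite extension of $R$, with $\bar g=\bar\zeta$ for some $\zeta\in Z_d$. Then $|\nu_1|$ is at most the largest absolute value of a coefficient of $F(g)-1$.
\end{itemize}
To see this, spread out over a finitely generated subring of $\C$ which is smooth over $\mathbb{Z}$, localise at a minimal prime over $p$, and extend. Property (R3) uses Lemma~\ref{lem: rigid}. For (R4), note that there are finitely many pairs $(\zeta,t_\star)$ with $\zeta'(t_\star)=0$. For large $p$ every zero of $\bar\zeta'$ is the reduction of such a $t_\star$, and the equations of integral dependence from Lemma~\ref{lem: cusp} have coefficients in the local ring of $W_R$ at $(\bar\zeta,\bar t_\star)$. These equations give the inequality.

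Let $K$ be an algebraic closure of the fraction field of $R$. Tangent curves of a given degree are finite in number, so they are defined over the algebraic closure of a field of definition of $E$. We may therefore count them over $K$ in place of $\C$.

The special fibre of $E$ has at most $p$ points killed by $p$. After a finite extension of $R$ we can thus choose $P'\in E(R)$ with the same reduction as $P$, such that $P'-P$ has order $p$. This point has level $pd$.

\subsection{Statement} Let $n>c$ satisfy $p\mid n+c$. By (R1), neither $n$ nor $n+1$ is divisible by $p$. Put
\[ D=(n+c)d,\qquad \bar\gamma=(-1)^n\big(-1/T(\bar\zeta_0)\big)^c\in k^\times.\]

\begin{definition} A \emph{decorated polynomial} consists of a polynomial $\bar M=\tau^{n+1}+O(\tau^{n-1})$ in $k[\tau]$ with $n$ distinct critical points, together with a point $\zeta_j\in Z_d$ for each critical point $\bar\tau_j$, such that
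\[ \bar M(\bar\tau_j)=\bar\gamma\,T(\bar\zeta_j).\]
The numbering of the critical points is not part of the data. The \emph{weight} is $\prod_{j=1}^n\mu(\zeta_j)$.\end{definition}

\begin{theorem}\label{thm: gluing} The number of immersed tangent curves of degree $D$ at $P'$ is at least the sum of the weights of all decorated polynomials.\end{theorem}

The proof occupies the rest of this section. Fix a decorated polynomial and put $\bar\Pi=\prod_j(\tau-\bar\tau_j)$, so that $\bar M'=(n+1)\bar\Pi$.

\subsection{The gluing equations} We have $P'=(\eps_0,O(\eps_0^2))$ with $0<|\eps_0|<1$. After extending $R$, choose $\delta$ and $\eps$ with
\[ \delta^{n+1}=\eps_0^{c-1},\qquad \eps=\eps_0\delta.\]
Then $|\eps_0|<|\delta|<1$ and $\eps_0^c=\delta^n\eps$.

Put $d_0=cd$ and $d_j=d$ for $j\geq1$. Our unknowns are the coefficients of triples $(\ell_j,w_j)\in\Aaff^{3d_j-1}$ for $0\leq j\leq n$, together with scalars $\rho_0,\ldots,\rho_n$, $\tau_1,\ldots,\tau_n$ and $b$. We write $(T_j,S_j)$ for the leading coefficient of $w_j$. Let $\Acal$ be the completion of the polynomial ring over $R$ in these unknowns at the $k$-point
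\[ (\ell_j,w_j)=\bar\zeta_j,\qquad \tau_j=\bar\tau_j,\qquad \rho_0=-1/T(\bar\zeta_0),\qquad \rho_j=\bar\gamma/\bar\Pi'(\bar\tau_j),\qquad b=0.\]

We place the $j$th curve on a small disc $|t_j|\leq1$ in the $t$-line, where
\[ t_0=\frac{t+1}{r_0},\quad r_0=\eps_0\rho_0,\qquad\qquad t_j=\frac{t-\delta\tau_j}{r_j},\quad r_j=\delta\eps\rho_j\quad(j\geq1).\]
Let $L_j=r_j^{d_j}\ell_j(t_j)$, which is monic in $t$, and let $L=\prod_{j=0}^nL_j$. We consider the map
\[ x(t)=P'+\sum_{j=0}^n\frac{w_j(t_j)}{\ell_j(t_j)}\]
and seek to solve
\begin{equation}\label{eqn: global} F(L,Lx)=\Gamma\cdot\big(1+b(t+1)\big),\qquad\text{where }\Gamma=r_0^{3cd}\prod_{j\geq1}L_j(-1)^3.\end{equation}
The unknown $b$ allows for one extra contact point with $E$. It will turn out to vanish.

Define
\[ h_j=x-\frac{w_j(t_j)}{\ell_j(t_j)},\qquad a_j=\frac{\Gamma\cdot(1+b(t+1))}{r_j^{3d_j}\prod_{i\neq j}L_i^3}.\]
As the formulae below show, these have entries in $\Acal\langle t_j\rangle$, and $h_j\equiv0$ modulo $\pi$. Let $\Ecal_j=\Ecal(h_j,a_j)$.

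Both sides of \eqref{eqn: global} have degree less than $3D$, since $P'\in E$. The $L_j$ are pairwise coprime once $\pi$ is inverted. So after inverting $\pi$, equation \eqref{eqn: global} holds as soon as it holds modulo each $L_j^3$, that is, as soon as all the $\Ecal_j$ vanish.

For $j=0$, put $s=\eps_0t_0$, so that $t=-1+\rho_0s$. Then $h_0=\eps_0H(s)$ and $a_0=\sfa(s)$ with $\sfa(0)=1$, and
\begin{equation}\label{eqn: disc 0} H\equiv(1,0),\qquad \sfa\equiv(1+b\rho_0s)(1-\rho_0s)^{-3nd}\mod\pi.\end{equation}

For $j\geq1$, put $s=\eps t_j$ and $t=\delta\tau$, so that $\tau=\tau_j+\rho_js$. Write $\gamma=(-1)^n\rho_0^c$ and $\Pi=\prod_{i=1}^n(\tau-\tau_i)$. The powers of $\eps_0$ and $\delta$ in $a_j$ cancel, because $\eps_0^c=\delta^n\eps$. Thus $a_j=\sfa(s)$ is a power series in $s$ over $\Acal$, and
\begin{equation}\label{eqn: a on disc j} \sfa\,s^{-3d}\equiv(1+b)\big(\gamma/\Pi(\tau)\big)^{3d}\mod\pi.\end{equation}

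Finally, let $u=P'+w_0(t_0)/\ell_0(t_0)$. Its expansion at $t=0$ lies in $\eps_0\Acal[[t]]^2$, and
\begin{equation}\label{eqn: u} \frac{u}{\eps_0}\equiv\Big(1+\frac{\rho_0T_0}{1+t},\ \frac{\rho_0S_0}{1+t}\Big)\mod\eps_0.\end{equation}

\subsection{Existence of solutions}

\begin{proposition}\label{prop: flat} There is a quotient $\Ccal$ of $\Acal$ which is a free $R$-module of rank $\prod_{j=1}^n\mu(\zeta_j)$, and over which $u_1(0)=0$, $a_j|_{t_j=0}=1$ and $\Ecal_j=0$ for all $j$.\end{proposition}

\begin{proof} Let $\Bcal$ be the quotient of $\Acal$ by
\[ \Ecal_j'\quad(0\leq j\leq n),\qquad a_j|_{t_j=0}-1\quad(1\leq j\leq n),\qquad u_1(0)/\eps_0.\]
By Lemma~\ref{lem: balancing}(1), the first set of equations reduces modulo $\pi$ to generators of the ideals $\Ical_j$. Moreover $\Ecal_0'\equiv\Ecal'(0,1)$ modulo $\eps_0$, so $S_0\in\eps_0\Bcal$. By \eqref{eqn: u}, over $\Bcal$ we have
\[ \rho_0T_0\equiv-1\mod\pi,\qquad u_1(\delta\tau)=\eps\big(\tau+O(\pi)\big),\qquad u_2=O(\eps_0^2).\]
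Since $|\eps_0^2|<|\eps|$, it follows for $j\geq1$ that $h_j=\eps H(s)$, with $H_2\equiv0$ and
\begin{equation}\label{eqn: h on disc j} \frac{T_j}{s}+H_1\equiv\tau+\sum_{i=1}^n\frac{\rho_iT_i}{\tau-\tau_i}\mod\pi.\end{equation}
Write the right-hand side as $M/\Pi$, where $M$ is monic of degree $n+1$.

Lemma~\ref{lem: balancing}(2) now applies over $\Bcal$. It gives $\Ecal_0''=\eps_0G_0$ and $\Ecal_j''=\eps G_j$ for $j\geq1$. Define $\Ccal=\Bcal/(G_0,\ldots,G_n)$. We compute $\Ccal/\pi$.

By \eqref{eqn: disc 0},
\[ G_0\equiv3cd-T_0\rho_0(b+3nd)\equiv b+3D\equiv b,\]
because $p\mid D$. So $b=0$ in $\Ccal/\pi$. By \eqref{eqn: a on disc j} and the uniqueness of $3d$th roots with a given residue, the equation $a_j|_{t_j=0}=1$ becomes $\rho_j=\gamma/\Pi'(\tau_j)$. Hence $M$ is determined by
\[ \deg(M-\tau\Pi)\leq n-1,\qquad M(\tau_j)=\gamma T_j.\]
By \eqref{eqn: a on disc j} and \eqref{eqn: h on disc j}, the remaining equations are
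\[ G_j\equiv3d\,\Res_{\tau_j}\frac{M\,\Pi'}{\Pi^2}\,\mathrm{d}\tau=3d\,\frac{M'(\tau_j)}{\Pi'(\tau_j)}.\]
Our decorated polynomial is a solution of these at the closed point.

We claim that their Jacobian with respect to the $\tau_j$ is invertible there. Take a first-order variation of the $\tau_j$ which preserves the equations, with the $\gamma T_j$ fixed. The equations say that $M'=(n+1)\Pi$. Together with $\deg(M-\tau\Pi)\leq n-1$, this forces the coefficient of $\tau^n$ in $M$ to vanish. So the variation $\dot M$ has degree at most $n-1$. It vanishes at each $\bar\tau_j$, since $M(\tau_j)$ is fixed and $M'(\tau_j)=0$. Hence $\dot M=0$, and so $\dot\Pi=0$. This proves the claim.

By Hensel's lemma, $\Ccal/\pi$ is the tensor product of the local rings of the special fibres of the $Z_{d_j}$ at the points $\bar\zeta_j$. It has length $\prod_{j\geq1}\mu(\zeta_j)$ by (R2) and (R3). We have imposed exactly as many equations as there are unknowns. These equations and $\pi$ therefore form a system of parameters in the regular local ring $\Acal$, and hence a regular sequence. So $\Ccal$ is finite and flat over $R$.\end{proof}

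\subsection{Solutions are immersed tangent curves}

\begin{proposition}\label{prop: immersed} At every $K$-point of $\Ccal$ we have $b=0$, and the map $f=[L,Lx]$ is the normalisation of an immersed tangent curve of degree $D$ at $P'$.\end{proposition}

\begin{proof} Enlarge $R$ so that the point is defined over it. The roots of $L$ satisfy $|t|\leq1$, where the right-hand side of \eqref{eqn: global} does not vanish. So $f$ has degree $D$, and $f(\infty)=P'$.

Suppose that $b\neq0$. Then $f^\star E=(3D-1)\cdot\infty+t_\star$ with $|t_\star|>1$. Since $3DP'=0$, equation \eqref{eqn: Abel} gives $f(t_\star)=P'$. But $T_0$ is a unit, so the term $j=0$ dominates in $x_1(t_\star)-\eps_0$, which has absolute value $|\eps_0/t_\star|\neq0$. This contradiction shows that $b=0$.

An unramified map from $\PP^1$ is birational onto its image. It remains to show that $f$ is unramified, which we do on five regions covering $\PP^1(K)$.

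\smallskip\noindent\emph{(a) The region $|t+1|>|\eps_0|$, $|t|>|\delta|$.} In $\mathrm{d}x_1/\mathrm{d}t$, the term $j=0$ has absolute value $|\eps_0|/|t+1|^2$. The other terms are bounded by $|\eps_0\delta^2/t^2|$, which is strictly smaller. At $\infty$, the coefficient of $1/t$ in $x_1$ is $\sum_jr_jT_j\neq0$.

\smallskip\noindent\emph{(b) The disc $|t_0|\leq1$.} Here $f$ reduces to $\bar\zeta_0$, which is unramified.

\smallskip\noindent\emph{(c) The region where $|\tau-\tau_j|=1$ for all $j\geq1$.} The functions $x_1/\eps$ and $y/\eps^{3d}$ reduce to $\bar M/\bar\Pi$ and $(\bar\gamma/\bar\Pi)^{3d}$. The second is unramified unless $\bar\Pi'=0$. At such a point the first has derivative $n+1\neq0$.

\smallskip\noindent\emph{(d) The annuli $|\eps|<|\tau-\tau_j|<1$.} We have $\mathrm{d}\log y=-3\sum_i\mathrm{d}\log L_i$. Since $d$ is a unit, the term $i=j$ strictly dominates the others.

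\smallskip\noindent\emph{(e) The discs $|t_j|\leq1$ with $j\geq1$.} This is where $\zeta_j$ may have cusps. Put
\[ \theta=\sfa^{-1/3d}\in1+sR[[s]],\qquad \sigma=s\theta,\qquad v=\sigma/\eps=t_j\theta.\]
Then $v$ is a coordinate on the disc, and $\theta$ and $H$ are power series in $\sigma=\eps v$ with coefficients in $R$. The triple
\[ \mathbf{f}=\theta^d\cdot(\ell_j,\ w_j+\eps H\ell_j)\]
lifts $f$, reduces to $\bar\zeta_j$, and satisfies $F(\mathbf{f})=1$.

We expand $\mathbf{f}$ in $v$, using $\theta^dt_j^{d-i}=v^{d-i}\theta^i$ and the absence of a term $t_j^{d-1}$ in $\ell_j$. For $m\geq1$, the coefficient of $v^{d+m}$ is divisible by $\eps^{m+2}$ in $\mathbf{f}_0$, and by $\eps^{m+1}$ in $\mathbf{f}_1$ and $\mathbf{f}_2$. Modulo $\eps^3$, the coefficient of $v^{d+1}$ in $\mathbf{f}_1$ is $\eps^2\lambda$, where $\lambda$ is the coefficient of $\sigma$ in
\[ T_j\theta/\sigma+H_1=T_j/s+H_1.\]
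By \eqref{eqn: a on disc j} and \eqref{eqn: h on disc j}, this function reduces to $\bar M/\bar\Pi$, and $\sigma$ reduces to $\bar\Pi/\bar\gamma$. From $\bar M'=(n+1)\bar\Pi$ we obtain
\[ \bar M=\bar M(\bar\tau_j)+\frac{n+1}{2\bar\Pi'(\bar\tau_j)}\,\bar\Pi^2+O(\bar\Pi^3),\qquad\text{so that}\qquad\bar\lambda=\frac{(n+1)\bar\gamma}{2\bar\Pi'(\bar\tau_j)}\neq0.\]

Suppose that $f$ is ramified at $v_\star$, with $|v_\star|\leq1$. Then $\mathbf{f}'(v_\star)$ is proportional to $\mathbf{f}(v_\star)$, and $F(\mathbf{f})=1$ forces $\mathbf{f}'(v_\star)=0$. Truncate $\mathbf{f}_0$ after degree $d$, and $\mathbf{f}_1,\mathbf{f}_2$ after degree $d+1$. The resulting triple $\tilde g$ is congruent to $\mathbf{f}$ modulo $\eps^3$, and hence so is $g=\tilde g-\tilde g'(v_\star)v$. Now $(g,v_\star)$ is a point of $W$ with $F(g)\equiv1$ modulo $\eps^3$ and $|\nu_1|=|\eps|^2$. This contradicts (R4).\end{proof}

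\subsection{Solutions are distinct}

\begin{proof}[Proof of Theorem~\ref{thm: gluing}] Consider two solutions, possibly attached to different decorated polynomials, which define the same curve. The two maps differ by an affine substitution $\phi$ in $t$.

In both solutions the roots of $L$ lie in two residue classes, which contain $cd$ and $nd$ roots respectively. Since $n\neq c$, the substitution $\phi$ matches the factors $L_0$, and hence the partial fractions $u$. It therefore fixes $-1$, which is the mean of the roots of $L_0$. It also fixes $0$, which by \eqref{eqn: u} is the only zero of $u_1$ in the residue class of the other roots. So $\phi$ is the identity.

The remaining factors $L_j$ are recovered, up to renumbering, by sorting the roots according to the residue of $t/\delta$. The mean of the roots of $L_j$ is $\delta\tau_j$. The constant $\Gamma$ is recovered from \eqref{eqn: global}. The equation $a_j|_{t_j=0}=1$ then determines $\rho_j^{3d_j}$ for every $j\geq0$. The residue of $\rho_j$ is prescribed in terms of $\bar\zeta_0$ and the $\bar\tau_i$, so $\rho_j$ is determined. The triples $(\ell_j,w_j)$ are now recovered from the partial fractions of $x$. Hence the two decorated polynomials coincide, and so do the two solutions.

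It remains to show that $\Ccal\otimes_RK$ is reduced. Consider a tangent vector at a $K$-point. By \eqref{eqn: Abel} over the dual numbers, the extra contact point still maps to $P'$. Since $f$ is unramified at $\infty$, we get $b=0$ to first order. By Lemma~\ref{lem: rigid}, the deformation of $f$ is given by an infinitesimal affine substitution. The factorisation of $L$ and the partial fractions of $x$ lift uniquely to the dual numbers. So this substitution fixes the mean of the roots of $L_0$ and the simple zero $0$ of $u_1$, and is trivial. The previous paragraph then shows that every unknown is constant to first order.

By Proposition~\ref{prop: flat}, the number of solutions attached to a decorated polynomial equals its weight. By Proposition~\ref{prop: immersed} and the above, they give distinct immersed tangent curves.\end{proof}

\section{Counting the glued curves}\label{sec: counting}

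\noindent For a point $P$ of level $d$, let $\Imm(P)$ be the number of immersed tangent curves of degree $d$ at $P$. We call $P$ \emph{good} if $\Imm(P)\geq1$ and $P$ supports an immersed tangent curve of degree $cd$ for some $c\geq2$.

\subsection{Flex points}

\begin{lemma}\label{lem: flex} Every smooth cubic has a good flex.\end{lemma}

\begin{proof} The flex line is an immersed tangent curve of degree one. Write $E$ as $y^2=x^3+\alpha x+\beta$. If $\alpha\neq0$, choose $\beta'$ with $4\alpha^3+27\beta'^2=0$. The nodal cubic $y^2=x^3+\alpha x+\beta'$ meets $E$ only at the flex at infinity, and is smooth there.

If $\alpha=0$, then $E$ is projectively equivalent to the Fermat cubic. Mahler's identity \cite{Mah}
\[ (9t^4)^3+(3t-9t^4)^3+(1-9t^3)^3=1\]
gives a quartic maximally tangent at the flex $[1,-1,0]$. The derivatives of the three polynomials have no common zero, and $(1-9t^3)/9t^4$ has a simple zero at $\infty$. So this quartic is immersed.\end{proof}

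\subsection{The inductive step} We know nothing about the values $T(\zeta)$, and most of them might coincide or vanish. To ensure that polynomials with the required critical values exist, we alternate arbitrary curves with immersed ones.

\begin{proposition}\label{prop: step} Let $P$ be a good point of level $d$, with $c$ as above. For every sufficiently large prime $p$ there is a good point $P'$ of level $pd$ with
\[ \Imm(P')\geq\tfrac12\big(m_d\cdot\Imm(P)\big)^{\lfloor(p-c)/2\rfloor}.\]
\end{proposition}

\begin{proof} First take $n=p-c$, so that $n+1<p$. Call a word $(\zeta_1,\ldots,\zeta_n)$ in the points of $Z_d$ \emph{admissible} if consecutive letters have different values of $T$. We attach a decorated polynomial to each admissible word.

Let $\Sigma\subseteq k$ be the set of values $\bar\gamma T(\bar\zeta)$. The maximal prime-to-$p$ quotient of $\pi_1(\Aaff^1_k\setminus\Sigma)$ is free on elements $g_\sigma$, for $\sigma\in\Sigma$. Each $g_\sigma$ generates an inertia group over $\sigma$, and their product in a suitable order generates an inertia group over $\infty$ \cite[XIII, 2.12]{SGA}. The symmetric group on $\{0,\ldots,n\}$ has order prime to $p$. We may therefore define a cover by
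\[ g_\sigma\longmapsto\prod_{j\,:\ \bar\gamma T(\bar\zeta_j)=\sigma}(j-1,\ j).\]
By admissibility, the transpositions in each product are disjoint. The product of all $n$ adjacent transpositions, taken in any order, is an $(n+1)$-cycle. So the cover is connected, tame, and totally ramified over $\infty$, with $n$ further ramification points, all simple. By the Riemann--Hurwitz formula it has genus zero. In a suitable coordinate it is given by a polynomial $\tau^{n+1}+O(\tau^{n-1})$. We decorate the critical point corresponding to $(j-1,j)$ by $\zeta_j$.

The decorated polynomial determines the labelled transpositions up to simultaneous conjugation. They are the edges of a labelled path, so the word is determined up to reversal.

To build admissible words, choose the letters in even positions arbitrarily. Each such position contributes total weight $3d\,m_d\geq m_d$. In each odd position choose any of the $\Imm(P)$ immersed curves. Its $3d\geq3$ normal forms have distinct values of $T$, so one of these values differs from those of both neighbours. Theorem~\ref{thm: gluing} now gives the stated inequality. In particular $\Imm(P')\geq1$.

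To see that $P'$ is good, take $n=2p-c$. Define the Chebyshev polynomial $C$ by $C(\xi+\xi^{-1})=\xi^{n+1}+\xi^{-n-1}$. Since $p\nmid2(n+1)$, it has $n$ distinct critical points in $k$, with critical values $\pm2$. Choose two normal forms of an immersed curve of degree $d$ at $P$. Affine changes of source and target turn $C$ into a polynomial decorated by these two. Theorem~\ref{thm: gluing} then gives an immersed tangent curve of degree $2pd$ at $P'$.\end{proof}

\begin{remark} The last paragraph applies to any $n>c$ with $p\mid n+c$. Taking $P$ to be a flex, we see that $E$ has an immersed tangent curve in every degree which has a sufficiently large prime factor.\end{remark}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm: B}] Start from the flex $P_0$ of Lemma~\ref{lem: flex}, and apply Proposition~\ref{prop: step} repeatedly with large primes. We obtain good points $P_i$ of levels $d_i\to\infty$, such that the numbers $\beta_i=\frac{1}{d_i}\log\Imm(P_i)$ satisfy
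\[ \beta_{i+1}\geq\frac12\Big(\beta_i+\frac{\log m_{d_i}}{d_i}\Big)-\frac1{i+1}.\]
We also have $0\leq\beta_i\leq\frac1{d_i}\log m_{d_i}$. By Proposition~\ref{prop: virtual growth}, the finite number $\beta=\liminf\beta_i$ satisfies $\beta\geq\frac12(\beta+\kappa)$. Hence $\beta_i\to\kappa$.

Choose $i$ with $\beta_i>(1-\eta)\kappa$, and put $d=d_i$. Since $m_d\geq\Imm(P_i)$, Proposition~\ref{prop: step} gives, for every large prime $p$, a point $P'$ of level $pd$ with
\[ \log\Imm(P')\geq\beta_i\,pd-O(1).\]
As $\log m_{pd}=\kappa pd+o(p)$, the theorem follows.\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: A}] Proposition~\ref{prop: upper} gives $A^{\mathrm{imm}}(D)\leq A(D)\leq e^{\kappa D+o(D)}$. For the lower bound, fix $\eta>0$ and take $d$ as in Theorem~\ref{thm: B}. Let $p$ be the largest prime with $pd\leq D$. By the prime number theorem, $pd/D\to1$ as $D\to\infty$. Therefore
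\[ \liminf_{D\to\infty}\frac{\log A^{\mathrm{imm}}(D)}{D}\geq(1-\eta)\lim_{p\to\infty}\frac{\log m_{pd}}{pd}=(1-\eta)\kappa.\]
Letting $\eta\to0$ completes the proof.\end{proof}

\begin{thebibliography}{CGKT2}
\footnotesize

\bibitem[BN]{BN} L.~J. Barrott and N.~Nabijou, \emph{Tangent curves to degenerating hypersurfaces}, arXiv:2007.05016.

\bibitem[BHT]{BHT} F.~Bogomolov, B.~Hassett and Y.~Tschinkel, \emph{Constructing rational curves on K3 surfaces}, Duke Math. J. 157 (2011).

\bibitem[Bou]{Bou} P.~Bousseau, \emph{A proof of N.~Takahashi's conjecture for $(\PP^2,E)$ and a refined sheaves/Gromov--Witten correspondence}, arXiv:1909.02992.

\bibitem[dBE]{dBE} N.~G. de Bruijn and P.~Erd\H{o}s, \emph{Some linear and some quadratic recursion formulas II}, Indag. Math. 14 (1952).

\bibitem[CC]{CC} C.~Cadman and L.~Chen, \emph{Enumeration of rational plane curves tangent to a smooth cubic}, arXiv:math/0701406.

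\bibitem[Che]{Che} X.~Chen, \emph{A simple proof that rational curves on K3 are nodal}, Math. Ann. 324 (2002).

\bibitem[CZ]{CZ} X.~Chen and Y.~Zhu, \emph{$\Aaff^1$ curves on log K3 surfaces}, arXiv:1602.02204.

\bibitem[CKYZ]{CKYZ} T.-M. Chiang, A.~Klemm, S.-T. Yau and E.~Zaslow, \emph{Local mirror symmetry: calculations and interpretations}, arXiv:hep-th/9903053.

\bibitem[CGKT1]{CGKT1} J.~Choi, M.~van Garrel, S.~Katz and N.~Takahashi, \emph{Log BPS numbers of log Calabi--Yau surfaces}, arXiv:1810.02377.

\bibitem[CGKT2]{CGKT2} J.~Choi, M.~van Garrel, S.~Katz and N.~Takahashi, \emph{Sheaves of maximal intersection and multiplicities of stable log maps}, arXiv:1908.10906.

\bibitem[GGR]{GGR} M.~van Garrel, T.~Graber and H.~Ruddat, \emph{Local Gromov--Witten invariants are log invariants}, Adv. Math. 350 (2019).

\bibitem[Gat]{Gat} A.~Gathmann, \emph{Relative Gromov--Witten invariants and the mirror formula}, Math. Ann. 325 (2003).

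\bibitem[Gr\"a]{Gra} T.~Gr\"afnitz, \emph{Tropical correspondence for smooth del Pezzo log Calabi--Yau pairs}, J. Algebraic Geom. 31 (2022).

\bibitem[GRZ]{GRZ} T.~Gr\"afnitz, H.~Ruddat and E.~Zaslow, \emph{The proper Landau--Ginzburg potential is the open mirror map}, arXiv:2204.12249.

\bibitem[SGA1]{SGA} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[KZ]{KZ} A.~Klemm and E.~Zaslow, \emph{Local mirror symmetry at higher genus}, arXiv:hep-th/9906046.

\bibitem[LL]{LL} J.~Li and C.~Liedtke, \emph{Rational curves on K3 surfaces}, Invent. Math. 188 (2012).

\bibitem[Mah]{Mah} K.~Mahler, \emph{Note on Hypothesis K of Hardy and Littlewood}, J. London Math. Soc. 11 (1936).

\bibitem[Ran]{Ran} Z.~Ran, \emph{The number of unisecant rational cubics to a plane cubic}, Quart. J. Math. 49 (1998).

\bibitem[RV]{RV} F.~Rodriguez Villegas, \emph{Modular Mahler measures I}, in Topics in number theory, Kluwer, 1999.

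\bibitem[Sti]{Sti} J.~Stienstra, \emph{Mahler measure variations, Eisenstein series and instanton expansions}, arXiv:math/0502193.

\bibitem[Tak1]{Tak1} N.~Takahashi, \emph{Curves in the complement of a smooth plane cubic whose normalizations are $\Aaff^1$}, arXiv:alg-geom/9605007.

\bibitem[Tak2]{Tak2} N.~Takahashi, \emph{On the multiplicity of reducible relative stable morphisms}, arXiv:1711.08173.

\end{thebibliography}

\end{document}
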